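\documentclass[11pt]{amsart}

\title{Counting minimal surfaces of fixed genus in the 3-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\abs}[1]{{\lvert#1\rvert}}
\newcommand{\norm}[1]{{\lVert#1\rVert}}
\newcommand{\half}{\tfrac{1}{2}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\deriv}{\mathrm{d}}
\DeclareMathOperator{\Order}{O}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\trace}{tr}
\DeclareMathOperator{\Area}{Area}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\SU}{\mathrm{SU}_2}

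\begin{document}

\begin{abstract}
We prove that for every $g\ge2$ the round 3-sphere contains at least $e^{c\sqrt A}$ closed immersed minimal surfaces of genus $g$ and area at most $A$, for large $A$, by dressing the Lawson surface along curvature lines through its umbilics.
\end{abstract}

\maketitle

\section*{Introduction}

In this paper we show that closed minimal surfaces of a fixed genus $g\ge 2$ are abundant in the round sphere $\bbS^3$. There is a constant $c=c(g)>0$ such that for all large $A$ there are at least
\[
    e^{c\sqrt{A}}
\]
pairwise non-congruent closed orientable immersed minimal surfaces of genus $g$ and area at most $A$. They have no branch points, and none of them covers another surface. This is Theorem~\ref{thm:count}. The same lower bound holds for triply periodic constant mean curvature ({\sc{cmc}}) surfaces of genus $3$ in $\bbR^3$ with a fixed cubic lattice and a fixed small mean curvature $H\neq0$ (Theorem~\ref{thm:periodic}).

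The only minimal $2$-spheres in $\bbS^3$ are the equators~\cite{Almgren}, and minimal tori are described by spectral curves~\cite{Hitchin,Bobenko}. In higher genus the monodromy of the associated family is generically irreducible~\cite{Heller}, and there is no such description. Lawson~\cite{Lawson} found examples of every genus. Further ones come from reflection~\cite{KPS,ChoeSoret}, from gluing~\cite{KapouleasYang} and from eigenvalue optimization~\cite{KKMS}, and loop group methods have been applied to the Lawson surfaces of high genus~\cite{HHT}. These constructions yield infinitely many surfaces by letting the genus grow. We know of no published lower bound in a fixed genus $g\ge2$ which tends to infinity with $A$. Embedded surfaces of a fixed genus have bounded area~\cite{ChoiSchoen}, so our examples of large area have self-intersections.

Our starting point is the construction of {\sc{cmc}} cylinders with umbilics by Kilian and Schmitt~\cite{KilianSchmitt}, in which reflection symmetries reduce the period problem to a question about the trace of the monodromy of Hill's equation. They study this trace for spectral values $\lambda$ on the unit circle. We study it near $\lambda=0$, on the boundary of a neighborhood $U$ of a graph of curvature lines through the umbilics of the Lawson surface $\xi_{g,1}$. There it detects a sequence of points $\mu_n\to0$ at which the monodromy of $U$ is reducible. At such points one can apply simple factor dressing~\cite{Uhlenbeck,TerngUhlenbeck}, as was done to add bubbles to cylinders and $n$-noids~\cite{SterlingWente,KSS}. Dressing at $\mu_n$ adds an area proportional to $n$, while two dressings together barely move the boundary of $U$. The dressed piece can therefore be glued back into the Lawson surface.

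Two difficulties arise. To obtain the exponent $\sqrt A$ we must control a composition of $\varepsilon N$ dressings with $n\approx N$, uniformly in $N$. This is possible because the umbilic keeps the points $\mu_n$ away from the resonances of Hill's equation, provided the dressings are performed in a suitable order. Secondly, we have no direct estimates for the Jacobi operator on the dressed piece. We avoid them by using that dressing is an involution, which carries the linearized problem back to the Lawson surface.

We prove no upper bound, and it remains open whether $\sqrt A$ is the true exponent. Tori and closed {\sc{cmc}} surfaces in $\bbR^3$ are not treated: the method needs an umbilic, and a starting surface known to have no symmetric Jacobi fields.

\section{The associated family}

We identify $\bbS^3$ with $\SU$ and use the following standard description of minimal surfaces~\cite{Uhlenbeck,Hitchin,Bobenko}.

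1. For a map $f$ from a Riemann surface to $\SU$ put $\Phi=\half(f^{-1}\deriv f)^{1,0}$. Then $f$ is a conformal minimal immersion if and only if $\Phi$ is nilpotent and nowhere zero, and the connections
\begin{equation}\label{eq:family}
    \nabla^\lambda=\deriv+(1-\lambda^{-1})\Phi-(1-\lambda)\Phi^\ast
\end{equation}
on the trivial $\bbC^2$-bundle are flat for all $\lambda\in\bbC^\times$. If a line subbundle $L$ is parallel for $\nabla^\lambda$, then $L^\perp$ is parallel for $\nabla^{1/\ol\lambda}$. We write $\Pi$ for the orthogonal projection onto $L$ and $\nu=i(2\Pi-1)$. Thus lines $L$ correspond to unit vector fields $f\nu$ along $f$.

2. Locally there is an $\SU$-valued frame $F$ with $F^{-1}\Phi F=\theta\,e_{12}$, where $e_{jk}$ are the elementary matrices. In this frame
\begin{equation}\label{eq:frame}
    \nabla^\lambda=\deriv+\begin{pmatrix} i\chi&\ol\eta-\lambda^{-1}\theta\\ \lambda\ol\theta-\eta&-i\chi\end{pmatrix}
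\end{equation}
with $(1,0)$-forms $\theta,\eta$ and a real form $\chi$. The holomorphic quadratic differential $q=4\theta\eta$ is a fixed imaginary multiple of the Hopf differential.

3. A \emph{flat coordinate} is a holomorphic coordinate $z=x+iy$ in which $q=\varsigma\tau\,\deriv z^2$ with constants $\varsigma=\pm i$ and $\tau>0$. We write the metric as $\tau e^{2\omega}\abs{\deriv z}^2$ and fix $F$ up to sign by $\theta=\half\sqrt\tau e^\omega\deriv z$. Then $2i\chi=\omega_z\deriv z-\omega_{\ol z}\deriv\ol z$ and
\begin{equation}\label{eq:gauss}
    \omega_{xx}+\omega_{yy}+2\tau\sinh2\omega=0\,.
\end{equation}
Put $p=\omega_z$ and $\lambda=\varsigma\tau/\kappa^2$. By~\eqref{eq:frame}, the line spanned by $F(1,X)^t$ with
\begin{equation}\label{eq:X}
    X=\varsigma\sqrt\tau\,\kappa^{-1}e^{u-\omega}
\end{equation}
is parallel if and only if
\begin{equation}\label{eq:riccati}
    u_z=2p-\kappa\sinh u\,,\qquad u_{\ol z}=\tau\kappa^{-1}\sinh(u-2\omega)\,.
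\end{equation}

Suppose that $\omega$ is $2\pi$-periodic in $y$. Parallel transport along a line $x=\mathrm{const}$ is then an equation of Hill type, whose Riccati form is
\begin{equation}\label{eq:hill}
    (\kappa-i\partial_y)u=2p-\kappa(\sinh u-u)-\tau\kappa^{-1}\sinh(u-2\omega)\,.
\end{equation}
Its period map is a M\"obius transformation of $X$. A periodic solution $u$ is a fixed point, and linearizing~\eqref{eq:hill} shows that its multiplier is $e^{-2\pi i\Theta}$, where
\begin{equation}\label{eq:Theta}
    \Theta=\frac1{2\pi}\int_0^{2\pi}\bigl(\kappa\cosh u+\tau\kappa^{-1}\cosh(u-2\omega)\bigr)\deriv y\,.
\end{equation}

\section{Simple factor dressing}

The transformation in Proposition~\ref{prop:dressing} is the simple factor dressing of~\cite{Uhlenbeck,TerngUhlenbeck}. We include the proof because we need the formulas. It is essential that dressing creates no singularities, whatever the position of the line.

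Let $\mu\in i\bbR$ with $0<\abs\mu<1$, let $L$ be parallel for $\nabla^\mu$, and put
\[
    b(\lambda)=\frac{\lambda-\mu}{1-\ol\mu\lambda}\,\frac{1-\ol\mu}{1-\mu}\,,\qquad
    h(\lambda)=\Pi+b(\lambda)(1-\Pi)\,,\qquad
    \beta=\frac\pi2-2\arctan(\operatorname{Im}\mu)\,.
\]

\begin{proposition}\label{prop:dressing}
The map $\tilde f=f\exp(\beta\nu)$ is a conformal minimal immersion with the same $q$ as $f$. Its family $\tilde\nabla^\lambda$ is $\nabla^\lambda$ gauged by $h(\lambda)$. The line $L^\perp$ is parallel for $\tilde\nabla^\mu$, and dressing $\tilde f$ with it gives back $f$. The area form of $\tilde f$ exceeds that of $f$ by
\begin{equation}\label{eq:area-form}
    -2i\,(1-\abs\mu^2)\,\mu^{-1}\,\deriv\trace(\Pi\Phi)\,.
\end{equation}
\end{proposition}

\begin{proof}
With respect to $L\oplus L^\perp$, the gauge leaves the diagonal blocks of $\nabla^\lambda$ unchanged. It divides the block $L\to L^\perp$, which vanishes at $\mu$, by $b$. It multiplies the block $L^\perp\to L$, which vanishes at $1/\ol\mu$, by $b$. Hence the gauged family is holomorphic on $\bbC^\times$ with simple poles at $0$ and $\infty$, and $L^\perp$ is parallel at $\mu$. The family is unitary for $\abs\lambda=1$ and equals $\deriv$ at $\lambda=1$. It therefore has the form~\eqref{eq:family} with
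\[
    \tilde\Phi=h(0)^{-1}\Phi\,h(0)\,,
\]
which is nilpotent and nowhere zero. Since $h(-1)$ is a constant multiple of $\exp(\beta\nu)$, its member at $\lambda=-1$ is $\deriv+\tilde f^{-1}\deriv\tilde f$. So it is the family of $\tilde f$. The line $L^\perp$ corresponds to $-\nu$, so dressing with it returns $f$.

Up to a constant factor, $q$ is the composition of $\Phi$ with the map $\ker\Phi\to\bbC^2/\ker\Phi$ induced by the $\lambda^0$-coefficient of $\nabla^\lambda$. This coefficient is gauged by $h(0)$ and changed by a commutator with $\tilde\Phi$, and such a commutator preserves $\ker\tilde\Phi$. Hence $q$ is unchanged.

Write $\Phi=\phi\,\deriv z$ in any holomorphic coordinate. The area density is $4\abs\phi^2=4\trace\phi\phi^\ast$. Let $\phi_{jk}$ be the entries of $\phi$ in a unitary basis adapted to $L\oplus L^\perp$. Flatness gives $\phi_{\ol z}=[\phi^\ast,\phi]$. Since $L$ is parallel, $\Pi_{\ol z}$ is off-diagonal with entries $(\Pi_{\ol z})_{21}=(1-\mu)\ol{\phi_{12}}$ and $(\Pi_{\ol z})_{12}=(1/\ol\mu-1)\ol{\phi_{21}}$. Hence
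\[
    \partial_{\ol z}\trace(\Pi\phi)=\mu\bigl(\abs\mu^{-2}\abs{\phi_{21}}^2-\abs{\phi_{12}}^2\bigr)\,.
\]
As $\abs{b(0)}=\abs\mu$, the bracket equals $(\abs{\tilde\phi}^2-\abs\phi^2)/(1-\abs\mu^2)$. This proves~\eqref{eq:area-form}.
\end{proof}

\begin{lemma}\label{lem:formulas}
In a flat coordinate let $\mu=\varsigma\tau/\kappa^2$ with $\kappa\in\bbR$, and let $L$ be given by~\eqref{eq:X}. Put $s=u+\ol u-2\omega$ and
\[
    E(s)=s+\log\frac{1+\tau\kappa^{-2}e^{-s}}{1+\tau\kappa^{-2}e^{s}}\,.
\]
Then
\begin{equation}\label{eq:step}
\begin{aligned}
    \tilde\omega&=\omega+E(s)\,,\\
    \tilde p&=p+E'(s)\bigl(-\kappa\sinh u+\tau\kappa^{-1}\sinh(\ol u-2\omega)\bigr)\,.
\end{aligned}
\end{equation}
Moreover $\tilde F=FK$ and $\tilde f\tilde F=fFK'$, where $K,K'\in\SU$ are smooth functions of $(1/\kappa,u,\omega,\tau)$ near the set $1/\kappa=u=0$. On this set they are constant off-diagonal matrices, and so have square $-1$.
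\end{lemma}

\begin{proof}
Let $l$ and $l_\perp$ be the unit vectors in the directions $(1,X)^t$ and $(-\ol X,1)^t$. Then $F^{-1}\tilde\Phi F=\theta Y$ with
\[
    Y=\frac{\bigl(l-Xb(0)^{-1}l_\perp\bigr)\bigl(Xl^\ast+b(0)\,l_\perp^\ast\bigr)}{1+\abs X^2}\,.
\]
Since $\abs X^2=\abs\mu e^s$, we have $e^{\tilde\omega-\omega}=\abs Y=e^{E(s)}$. Differentiating and using~\eqref{eq:riccati} gives $\tilde p$. The matrix $Y$ is smooth in $(1/\kappa,u,\omega,\tau)$ and equals $\varsigma e^{2u-2\omega}e_{21}$ at $1/\kappa=0$. The matrix $K$ is determined up to sign by $K^{-1}YK=\abs Ye_{12}$. Finally $K'=\exp(\beta F^{-1}\nu F)K$, and the first factor equals $\diag(i,-i)$ at $1/\kappa=0$.
\end{proof}

\section{The invariant line}\label{sec:line}

We now impose the symmetries of the Lawson surface. They allow us to read off from a single trace whether a neighborhood of the umbilics can be dressed.

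Fix $g\ge2$ and put $m=g+1$. Let $f_0:\Sigma\to\bbS^3$ be the embedded minimal surface $\xi_{g,1}$ of genus $g$. It has the following structure~\cite{Lawson,KPS}. Let $G$ be the product of the dihedral groups of orders $2m$ and $4$, acting on $\bbR^2\oplus\bbR^2$, so that $\abs G=8m$. Then $G$ acts on $\Sigma$, and is generated by the reflections in the edges of a fundamental quadrilateral $P$. This quadrilateral has the angle $\pi/m$ at one vertex $o$, and three right angles.

For any $G$-equivariant minimal immersion of $\Sigma$, the rotational symmetry forces $q$ to vanish to order at least $g-1$ at the four points in the orbit of $o$. These are all $4g-4$ zeros of $q$. The edges of $P$ are curvature lines, so $P$ is a rectangle in the metric $\abs q$. For a suitable orientation of $\Sigma$, a flat coordinate of $f_0$ thus identifies $P$ with a rectangle $[0,x_0]\times[0,\pi]$, where $o=0$. Fix $a>0$ with $9a<\min(x_0,\pi)$. For integers $1\le j<k\le9$ let $U_k$ be the union of the $G$-translates of $\{x\le ka\}\subset P$, and let the \emph{collar} $\calC_{j,k}$ be the closure of $U_k\setminus U_j$.

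Let $f$ be an equivariant minimal immersion of $U=U_k$, with its induced conformal structure. Let $\Omega$ be the universal cover of the component of $U$ containing $o$. The reflections in the three edges $x=0$, $y=0$, $y=\pi$ generate a group $W$ acting on $\Omega$ with fundamental domain $P\cap U$. Its orientation preserving subgroup $W^+$ contains the deck transformations. It is generated by a rotation of order $m$ about $o$ and a rotation of order $2$ about the vertex $i\pi$. With a suitable sense of rotation, their product is a translation by $\pm2\pi$ in $y$ along the collar.

The group $W$ acts on unit vector fields along $f$, and hence on lines. An element of $W^+$ changes $f$ by constant left and right factors, and so changes $\nabla^\lambda$ by a constant gauge. Therefore $W^+$ acts by M\"obius transformations on the $\nabla^\lambda$-parallel lines over $\Omega$, which we identify with their values at $o$. In a suitable basis the two generators act by
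\[
    M_0=\diag(e^{i\pi/m},e^{-i\pi/m})\quad\text{and}\quad
    M_1(\lambda)=\begin{pmatrix}m_{11}&m_{12}\\m_{21}&-m_{11}\end{pmatrix},
\]
where $M_1$ is holomorphic and has determinant $1$. Put $\Delta=(\trace M_0M_1)^2$ and
\[
    \vartheta=\tfrac12-\tfrac1m\in[\tfrac16,\tfrac12)\,.
\]
Then $\cos\pi\vartheta=\sin(\pi/m)$, and multiplying the matrices gives
\begin{equation}\label{eq:Delta}
    \Delta=4\cos^2(\pi\vartheta)\,(1+m_{12}m_{21})\,.
\end{equation}
We call $\mu\in i\bbR$ with $0<\abs\mu<1$ a \emph{simple point} of $f$ if it is a simple zero of $\Delta-4\cos^2\pi\vartheta$. At a simple point exactly one of $m_{12}$, $m_{21}$ vanishes. Hence there is exactly one $W^+$-invariant parallel line, \emph{the invariant line}. The translation $y\mapsto y+2\pi$ has multiplier $e^{-2\pi i\vartheta}$ or $e^{2\pi i\vartheta}$ at this line. We say that $\mu$ has \emph{type} $+1$ in the first case and $-1$ in the second. Simple points and their invariant lines move smoothly with $f$, and their types are locally constant.

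\begin{proposition}\label{prop:line}
Dressing with the invariant line at a simple point $\mu$ gives an equivariant minimal immersion $D_\mu f$ of $U$, with the same $q$ and $\Delta$ as $f$. It satisfies $D_\mu D_\mu f=f$. The type of $\mu$ is reversed, and the types of all other simple points are preserved.
\end{proposition}

\begin{proof}
Let $w\in W$ be a reflection. Then $w$ is antiholomorphic and $f\circ w=-ef^{-1}e$ for some $e\in\SU$. By~\eqref{eq:family}, the connection $w^\ast\nabla^\lambda$ gauged by $e^{-1}f$ is $\nabla^{-1/\lambda}$. The reflection sends a line $L$ to $(e^{-1}fL^\perp)\circ w$. Since $-1/\mu=1/\ol\mu$, it sends $\nabla^\mu$-parallel lines to $\nabla^\mu$-parallel lines. As $W^+$ is normal in $W$, uniqueness shows that the invariant line $L$ is fixed by all of $W$. Thus $f\nu$ descends and extends to a $G$-equivariant vector field on $U$, and $D_\mu f=f\cos\beta+f\nu\sin\beta$ is equivariant.

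For $\lambda\ne\mu,1/\ol\mu$ the gauge $h(\lambda)$ intertwines the actions of $W^+$. So it preserves $\Delta$ and the types of the other simple points. The invariant line of $D_\mu f$ at $\mu$ is $L^\perp$, which gives $D_\mu D_\mu f=f$. The multipliers at $L$ and at $L^\perp$ are the holonomies of $\mathrm{Hom}(L,L^\perp)$ and $\mathrm{Hom}(L^\perp,L)$ for the same diagonal blocks, and are therefore reciprocal.
\end{proof}

\section{Iterated dressing}

On a circle $x=\mathrm{const}$, dressing amounts to finding a periodic solution of~\eqref{eq:hill} and applying~\eqref{eq:step}. To leading order this multiplies the $k$-th Fourier coefficient of $p$ by $-(\kappa-k)/(\kappa+k)$. This factor is large near $k=-\kappa$. As is done to stabilize Newton interpolation, we order the values of $\kappa$ so that nearby steps have distant values.

A tuple $S=(n_1,\dots,n_J)$ of integers in $[N,2N]$ is \emph{admissible} if
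\begin{equation}\label{eq:admissible}
    \abs{n_j-n_{j'}}\ge\frac{N}{8\abs{j-j'}}+1\qquad\text{for }j\ne j'\,.
\end{equation}
The reversed tuple is then admissible too. Given signs $\epsilon_j=\pm1$, we consider complex numbers $\kappa_j$ with
\begin{equation}\label{eq:polydisc}
    \abs{\kappa_j-\epsilon_j(n_j+\vartheta)}<\tfrac1{12}\,.
\end{equation}
They satisfy $N\le\abs{\kappa_j}\le3N$ and have distance at least $1/12$ from $\bbZ$. This is where the umbilic enters, since $\vartheta$ would vanish for $m=2$. Put $B_j(k)=(\kappa_j-k)/(\kappa_j+k)$ for $k\in\bbZ$.

\begin{lemma}\label{lem:product}
There is an absolute constant $C_0$ such that the product of $\abs{B_j(k)}$ over any $\ell$ consecutive indices $j$ is at most $e^{C_0\ell\abs k/N}$ if $\abs k\le N/2$, and at most $Ne^{C_0\ell\abs k/N}$ if $\abs k>N/2$.
\end{lemma}

\begin{proof}
The first bound holds factor by factor. For the second we use $\abs{B_j(k)}\le1+6N/\abs{\kappa_j+k}$. The $\ell$ numbers $\abs{\operatorname{Re}\kappa_j}$ have mutual distances at least $N/(8\ell)$. Order them by their distance from $\abs k$. The $(r+1)$-st distance is then at least $rN/(16\ell)$. So the product is at most
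\[
    (1+72N)\prod_{r=1}^{\ell-1}\Bigl(1+\frac{96\ell}{r}\Bigr)\le73N(97e)^\ell\,.\qedhere
\]
\end{proof}

Let $\calA_\sigma$ be the Banach algebra of functions $\sum c_ke^{iky}$ with norm $\sum\abs{c_k}e^{\sigma\abs k}$, denoted $\norm{\cdot}_\sigma$. For an equivariant surface, $\omega$ is even in $y$, so $\omega$ and $p$ have real Fourier coefficients. For functions with this property $\ol{u(y)}=u(-y)$. In this section we replace $\ol u$ in~\eqref{eq:step} and in the definition of $s$ by $u(-y)$. This makes the recursion holomorphic.

\begin{proposition}\label{prop:iteration}
Given $\sigma,R>0$ there are $\varepsilon,C>0$ such that the following holds for all large $N$, all admissible tuples of length $J\le\varepsilon N$, and all signs. On the set of complex data satisfying~\eqref{eq:polydisc} and
\[
    \norm{\omega_0}_{2\sigma}<R\,,\qquad\norm{p_0}_{2\sigma}<R\,,\qquad\abs\tau<R\,,
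\]
there are holomorphic maps $u_j,\omega_j,p_j$ to $\calA_0$, for $1\le j\le J$, such that $u_j$ solves~\eqref{eq:hill} for $(\omega_{j-1},p_{j-1},\kappa_j)$, the pair $(\omega_j,p_j)$ is given by~\eqref{eq:step}, and
\begin{equation}\label{eq:small}
    \norm{u_j}_0+\norm{\omega_j+\omega_{j-1}}_0\le C/N\,.
\end{equation}
If $\tau$, the $\kappa_j$ and the Fourier coefficients of $\omega_0,p_0$ are real, then so are the Fourier coefficients of $u_j,\omega_j,p_j$.
\end{proposition}

\begin{proof}
Let $\Lambda\ge2C_0$ be a large constant, and put $\sigma_j=\sigma-j\Lambda/N$. We take $\varepsilon\le\sigma/\Lambda$, so that $\sigma_j\ge0$. Regard $B_j$ as a Fourier multiplier. By Lemma~\ref{lem:product},
\begin{equation}\label{eq:operator}
    \norm{B_j\cdots B_{j-\ell+1}}_{\calA_{\sigma_{j-\ell}}\to\calA_{\sigma_j}}\le1+Ne^{-\Lambda\ell/4}\,,
\end{equation}
and $\norm{B_j\cdots B_1p_0}_{\sigma_j}\le R$ as soon as $Ne^{-\sigma N/2}\le1$. Put
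\[
    p_j'=p_j+\frac{\tau}{2\kappa_{j+1}}\sinh2\omega_j\,.
\]
We prove by induction that $\omega_j$ and $p_j$ have norm at most $R+2$ in $\calA_{\sigma_j}$, and that
\begin{equation}\label{eq:induction}
    \norm{u_j}_{\sigma_j}+\norm{\omega_j+\omega_{j-1}}_{\sigma_j}+\norm{p_j+B_jp_{j-1}'}_{\sigma_j}\le C_1/N\,.
\end{equation}
Here $C_1$, $C_2$ and the implied constants depend only on $R$.

Assume this for all indices less than $j$. Then $r_0=p_0'-p_0$ and $r_l=p_l'+B_lp_{l-1}'$, for $0<l<j$, have norm at most $C_2/N$ in $\calA_{\sigma_0}$ and $\calA_{\sigma_l}$ respectively. Now
\[
    B_jp_{j-1}'=\pm B_j\cdots B_1p_0+\sum_{l=0}^{j-1}\pm B_j\cdots B_{l+1}r_l\,.
\]
By~\eqref{eq:operator},
\[
    \norm{B_jp_{j-1}'}_{\sigma_j}\le R+C_2\varepsilon+C_2\sum_{\ell\ge1}e^{-\Lambda\ell/4}\le R+1\,,
\]
if we first choose $\Lambda$ large and then $\varepsilon$ small.

We now work in $\calA_{\sigma_j}$, and write $\kappa=\kappa_j$, $\omega=\omega_{j-1}$. The operator $Z=(\kappa-i\partial_y)^{-1}$ has norm at most $12$, and $2\kappa Z=1+B_j$. Equation~\eqref{eq:hill} reads
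\[
    u=\kappa^{-1}(1+B_j)p_{j-1}'-Z\Bigl(\kappa(\sinh u-u)+\tau\kappa^{-1}\bigl(\sinh(u-2\omega)+\sinh2\omega\bigr)\Bigr).
\]
The first term has norm at most $(2R+4)/N$. On the ball of radius $(2R+5)/N$ the second term is $\Order(N^{-2})$ and has Lipschitz constant $\Order(N^{-1})$. So there is a unique solution $u_j$ in this ball. It depends holomorphically on the data, has real coefficients for real data, and satisfies
\[
    \kappa u_j=(1+B_j)p_{j-1}'+\Order(N^{-1})\,.
\]
By~\eqref{eq:step}, $\omega_j=-\omega_{j-1}+\Order(N^{-1})$ and
\[
    p_j=p_{j-1}-\kappa u_j+\Order(N^{-1})=-B_jp_{j-1}'+\Order(N^{-1})\,.
\]
The constants in this paragraph do not involve $C_1$ or $C_2$, so they determine a $C_1$ for which~\eqref{eq:induction} holds. The bounds by $R+2$ follow when $C_1\varepsilon\le1$.
\end{proof}

\section{The collar estimate}

We next translate Proposition~\ref{prop:iteration} into a statement about surfaces. For a small $G$-invariant function $v$ on a part of $\Sigma$, let $f_v$ be the normal graph of $v$ over $f_0$. From now on $\norm v$ is the $C^{2,1/2}$-norm. Immersions are considered up to equivariant reparametrization, and constants may depend on $g$ and $a$.

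Let $k-j\ge3$. Let $f$ be an equivariant minimal immersion of $U_k$ which on $\calC_{j,k}$ is a graph $f_v$ with $\norm v\le\delta$, where $\delta$ is small. Nothing further is assumed inside $U_j$. On a slightly smaller collar, $f$ has a flat coordinate close to that of $f_0$, in which the two mirror edges are $y=0$ and $y=\pi$. We fix its additive constant at one point of the edge $y=0$.

The function $\omega$ is a bounded solution of~\eqref{eq:gauss}. By interior analytic estimates~\cite{Morrey} there are $\sigma$ and $R$, independent of $f$, such that
\[
    \norm\omega_{2\sigma}+\norm p_{2\sigma}+\tau\le R-1
\]
on each circle $x=\mathrm{const}$ in a fixed neighborhood of $\calC_{j+1,k-1}$. For a smooth family of such immersions, denote the derivative with respect to the parameter by a dot. The same estimates for the linearized equations give
\begin{equation}\label{eq:dot-data}
    \norm{\dot\omega}_{2\sigma}+\norm{\dot p}_{2\sigma}+\abs{\dot\tau}\le C\norm{\dot v}\,.
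\end{equation}

Let $N$ be large and $N\le n\le2N$. Proposition~\ref{prop:iteration} with $J=1$ and~\eqref{eq:Theta} give a holomorphic function $\Theta(\kappa)=\kappa+\Order(1/N)$ on the disk $\abs{\kappa-n-\vartheta}<1/12$, with
\[
    \Delta(\varsigma\tau/\kappa^2)=4\cos^2\pi\Theta(\kappa)\,.
\]
By Rouch\'e's theorem the equation $\Theta=n+\vartheta$ has a unique solution $\kappa(n)=n+\vartheta+\Order(1/N)$. It is a simple root, it is holomorphic in the data $(\omega,p,\tau)$, and it is real for real data. Since $\sin2\pi\vartheta\ne0$,
\[
    \mu_n=\varsigma\tau/\kappa(n)^2
\]
is a simple point of $f$. Moreover $\kappa(n)$ is the only solution of $\Delta=4\cos^2\pi\vartheta$ within $N^{-1/2}$ of $n+\vartheta$. So $\mu_n$ is determined by $\Delta$ and $\tau$, and is not changed by dressing. For an admissible tuple $S$ put
\[
    D_Sf=D_{\mu_{n_J}}\cdots D_{\mu_{n_1}}f\,.
\]
For fixed $S$ this depends smoothly on $f$. By Proposition~\ref{prop:line}, its inverse is $D_{S'}$, where $S'$ is the reversed tuple.

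\begin{proposition}\label{prop:collar}
There are $\delta,\varepsilon,C>0$ such that the following holds for all large $N$, all $f$ as above, and all admissible $S$ of even length $J\le\varepsilon N$. The part of $D_Sf$ near $\calC_{j+1,k-1}$ is a graph $f_{\tilde v}$, and on $\calC_{j+1,k-1}$
\begin{equation}\label{eq:collar}
    \norm{\tilde v-v}\le C\frac JN\,,\qquad\norm{\dot{\tilde v}-\dot v}\le C\frac JN\norm{\dot v}\,,
\end{equation}
where the last norm is taken on $\calC_{j,k}$. The step $D_{\mu_n}$ changes the area inside the collar by
\begin{equation}\label{eq:area-step}
    \pi\abs G\,\epsilon\,n+\Order(1)\,,
\end{equation}
where $\epsilon$ is the type of $\mu_n$ for $f$. Formula~\eqref{eq:area-step} holds for odd $J$ as well.
\end{proposition}

\begin{proof}
Let $\epsilon_l$ be the type of $\mu_{n_l}$, and apply Proposition~\ref{prop:iteration} on each circle with $\kappa_l=\epsilon_l\kappa(n_l)$. Let $f^{(l)}$ be the surface after $l$ steps, and suppose that $(\omega_{l-1},p_{l-1})$ are the data of $f^{(l-1)}$. At $\mu_{n_l}$ the period map has two fixed points, with the distinct multipliers $e^{\mp2\pi i\vartheta}$. The periodic solution $u_l$ has $\Theta=\kappa_l+\Order(1/N)$, so its multiplier is $e^{-2\pi i\epsilon_l\vartheta}$. The earlier steps have not changed the type of $\mu_{n_l}$. Hence $u_l$ represents the invariant line, and by Lemma~\ref{lem:formulas} the data of $f^{(l)}$ are $(\omega_l,p_l)$.

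The data lie a fixed distance inside the domain of Proposition~\ref{prop:iteration}. By Cauchy's estimate and~\eqref{eq:dot-data} we first get $\abs{\dot\kappa_l}\le C\norm{\dot v}$ for all $l$. A second application, to~\eqref{eq:small}, gives
\[
    \abs{\dot u_l}+\abs{\dot\omega_l+\dot\omega_{l-1}}\le C\norm{\dot v}/N\,.
\]
Thus the matrices $K_l$ and $K_l'$ of Lemma~\ref{lem:formulas} are within $C/N$ of two constant matrices with square $-1$, and their derivatives are at most $C\norm{\dot v}/N$. The frame of $f^{(J)}$ is $FK_1\cdots K_J$, and
\[
    f^{(J)}=fF\,(K_1'\cdots K_J')\,(K_1\cdots K_J)^{-1}F^{-1}\,.
\]
All factors are unitary. So both products in brackets are within $CJ/N$ of $(-1)^{J/2}$, and have derivatives at most $C\norm{\dot v}J/N$. Also $\abs{\omega_J-\omega_0}\le CJ/N$. Since $\Phi$ is determined by the frame, $\omega$ and $\tau$, it follows that in the flat coordinate
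\[
    \norm{f^{(J)}-f}_{C^1}\le C\frac JN\,,\qquad\norm{\dot f^{(J)}-\dot f}_{C^0}\le C\frac JN\norm{\dot v}\,.
\]
For small $\varepsilon$ and $\delta$, the surface $f^{(J)}$ is therefore a graph over a neighborhood of $\calC_{j+1,k-1}$. The two estimates~\eqref{eq:collar} hold there with the $C^1$-norm and the $C^0$-norm on the left. The functions $v,\tilde v$ solve the minimal surface equation and $\dot v,\dot{\tilde v}$ solve its linearizations, so interior Schauder estimates give~\eqref{eq:collar}.

Finally, by~\eqref{eq:X} we have $\trace(\Pi\Phi)=\half\mu\kappa e^u(1+\abs X^2)^{-1}\deriv z$. The $G$-translates of a circle $x=\mathrm{const}$ have total length $\pi\abs G$ in $y$. Now~\eqref{eq:area-step} follows from~\eqref{eq:area-form}, \eqref{eq:small} and Stokes' theorem.
\end{proof}

Area is positive, so by~\eqref{eq:area-step} with $J=1$ the points $\mu_n$ of the Lawson surface have type $+1$ for all large $n$.

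\section{Surface construction}

Let $\calH(v)$ be the mean curvature of $f_v$. Kapouleas and Wiygul~\cite{KapouleasWiygul} proved that for $g\ge2$ every Jacobi field on $\xi_{g,1}$ is the normal part of a Killing field. No non-zero Killing field is $G$-invariant, so by averaging there is no non-zero invariant Jacobi field. Hence $\deriv\calH_0$ is invertible on invariant functions. For invariant $\psi,\dot\psi$ on $\Sigma$ with $\norm\psi$ small, this gives
\begin{equation}\label{eq:nondegenerate}
    \norm\psi\le C\norm{\calH(\psi)}_{C^{1/2}}\,,\qquad
    \norm{\dot\psi}\le C\norm{\deriv\calH_\psi\dot\psi}_{C^{1/2}}\,.
\end{equation}
We join the dressed piece to the rest of the Lawson surface with a cutoff function, and remove the error by the continuity method. Along the way we keep track of the undressed piece, to which~\eqref{eq:nondegenerate} can be applied.

\begin{theorem}\label{thm:construction}
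There are $\varepsilon,C>0$ such that for all large $N$, every admissible tuple $S$ of even length $J$ with $2\le J\le\varepsilon N$ gives rise to an equivariant minimal immersion $f_S:\Sigma\to\bbS^3$ with the following properties.
\begin{enumerate}
\item[(a)] Outside $U_2$ it is a graph over $\xi_{g,1}$ of norm at most $CJ/N$. The surface $D_{S'}f_S$ is a graph over $U_6$ with the same bound.
\item[(b)] For $N\le n\le2N$, the point $\mu_n$ has type $-1$ if and only if $n$ occurs in $S$.
\item[(c)] $\abs{\Area(f_S)-8\pi(g+1)(n_1+\dots+n_J)}\le CJ$.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Proposition~\ref{prop:collar} to $f_0$ on $U_9$ with the collar $\calC_{1,9}$. Then $D_Sf_0$ is a graph over $\calC_{2,8}$ of norm at most $CJ/N$. Cut off its graph function inside $\calC_{7,8}$ and extend by $f_0$. The result is an equivariant immersion of $\Sigma$. Its mean curvature $\varphi$ is smooth and supported in $\calC_{7,8}$, with $\norm\varphi_{C^{1/2}}\le CJ/N$.

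Fix a small $\delta$. Let $I$ be the set of $t\in[0,1]$ for which there is a smooth equivariant immersion $f$ of $\Sigma$ with mean curvature $t\varphi$ such that
\begin{enumerate}
\item[(i)] outside $U_2$ it is a graph $f_v$ with $\norm v<\delta$;
\item[(ii)] for $\hat f=D_{S'}(f|_{U_7})$, the graph over $\calC_{3,6}$ given by Proposition~\ref{prop:collar}, together with the part of $\hat f$ inside it, is a graph $f_{\hat v}$ over $U_6$ with $\norm{\hat v}<\delta$;
\item[(iii)] the points $\mu_n$ of $\hat f$ have type $+1$ for $N\le n\le2N$.
\end{enumerate}
For small $\varepsilon$ we have $1\in I$, with $\hat f=f_0$. We show that $I$ is closed and open.

\emph{A priori estimate.} Proposition~\ref{prop:collar} applied to $f$, $S'$ and $\calC_{2,7}$ bounds $v-\hat v$ on $\calC_{3,6}$. Since $f=D_S\hat f$, the same proposition applied to $\hat f$, $S$ and $\calC_{1,6}$ bounds it on $\calC_{2,5}$. Here the graph produced by the second application is $f_v$, because both describe the same surface and they agree over $\calC_{3,5}$. Hence
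\begin{equation}\label{eq:overlap}
    \norm{v-\hat v}\le CJ/N\quad\text{on }\calC_{2,6}\,.
\end{equation}
This is the whole common domain of $v$ and $\hat v$. With a fixed invariant cutoff function, interpolate to a function $\psi$ on $\Sigma$ which equals $\hat v$ on $U_3$ and $v$ outside $U_4$. By~\eqref{eq:overlap}, $\calH(\psi)=t\varphi+\Order(J/N)$ in $C^{1/2}$. Then~\eqref{eq:nondegenerate} and~\eqref{eq:overlap} give
\begin{equation}\label{eq:apriori}
    \norm\psi+\norm v+\norm{\hat v}\le CJ/N\,.
\end{equation}
We choose $\varepsilon$ so that the right hand side is at most $\delta/2$.

\emph{$I$ is closed.} Here $N$ and $S$ are fixed. Take a convergent sequence in $I$. By interior estimates, after passing to a subsequence, $v$ and $\hat v$ converge smoothly in the interiors of their domains. Since $D_S$ is continuous, the inner pieces $f=D_S\hat f$ converge smoothly to an immersion. The two limits agree on the collar. The resulting immersion of $\Sigma$ satisfies (i) and (ii) by~\eqref{eq:apriori}, and (iii) because types are locally constant.

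\emph{$I$ is open.} Conditions (i)--(iii) are open. Parametrize the equivariant surfaces near $f$ by invariant functions, using a transversal vector field along $f$ which outside $U_2$ is the direction of the graph. The linearized mean curvature is an elliptic operator of index zero. By the implicit function theorem it suffices to show that it has no kernel.

Let $\zeta$ be in the kernel. On $U_7$ it defines a Jacobi field. Every component of $U_7$ has a boundary, so by unique continuation the Jacobi operator without boundary conditions is surjective there. By averaging, the same is true on invariant functions. Hence $\zeta$ is the velocity of a family of equivariant minimal immersions of $U_7$. Applying $D_{S'}$ to this family gives a variation $\dot{\hat v}$ on $U_6$ with $\deriv\calH_{\hat v}\dot{\hat v}=0$. Outside $U_2$ put $\dot v=\zeta$, so that $\deriv\calH_v\dot v=0$. Let $\rho=\norm{\dot v}+\norm{\dot{\hat v}}$. The two applications of Proposition~\ref{prop:collar} above now give
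\[
    \norm{\dot v-\dot{\hat v}}\le C\rho J/N\quad\text{on }\calC_{2,6}\,.
\]
Interpolate to a function $\dot\psi$ on $\Sigma$ as before. By this estimate and~\eqref{eq:apriori}, $\deriv\calH_\psi\dot\psi=\Order(\rho J/N)$ in $C^{1/2}$. So by~\eqref{eq:nondegenerate},
\[
    \rho\le2\norm{\dot\psi}+C\rho J/N\le C\varepsilon\rho\,.
\]
For small $\varepsilon$ this forces $\rho=0$. Then $\zeta$ vanishes outside $U_2$, and everywhere by unique continuation.

Thus $0\in I$, and we let $f_S$ be a corresponding immersion. Property (a) is~\eqref{eq:apriori}. Property (b) follows from (iii) and Proposition~\ref{prop:line}. Property (c) follows from (iii) and~\eqref{eq:area-step}, since the graphs $f_v$ and $f_{\hat v}$ have bounded area.
\end{proof}

\section{Counting}

The types recover the entries of $S$ from the surface $f_S$ together with its group action. What is left is to produce many admissible tuples, and to check that little is lost by forgetting the action.

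\begin{theorem}\label{thm:count}
For every $g\ge2$ there is $c>0$ such that for all large $A$ there are at least $e^{c\sqrt A}$ closed orientable immersed minimal surfaces in $\bbS^3$ of genus $g$ and area at most $A$, no two of which differ by a reparametrization and an isometry of $\bbS^3$. None of them factors through a non-trivial covering.
\end{theorem}

\begin{proof}
We may assume $\varepsilon\le1/24$ in Theorem~\ref{thm:construction}. Let $J$ be the largest even integer not exceeding $\varepsilon N$. With $\{\cdot\}$ the fractional part, put
\[
    n_j=N+\bigl\lfloor N\{j\sqrt2\}\bigr\rfloor+d_j\,,\qquad d_j\in\{0,1\}\,,\quad1\le j\le J\,.
\]
The distance from $\ell\sqrt2$ to $\bbZ$ is at least $1/(4\ell)$ for $\ell\ge1$. With $\ell=\abs{j-j'}\le N/24$ this gives
\[
    \abs{n_j-n_{j'}}\ge\frac N{4\ell}-2\ge\frac N{8\ell}+1
\]
for all choices of $d_j$ and $d_{j'}$. So we obtain $2^J$ admissible tuples, with different underlying sets. By (c) the surfaces $f_S$ have area at most $CN^2$.

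Suppose that several of the $f_S$ are congruent to one immersion $f$. Each congruence carries over to $f$ an isometric action of $G$, a fundamental quadrilateral with labeled edges, and orientations of the surface and of $\bbS^3$. These data determine the points $\mu_n$ and their types, and so by (b) they determine $S$. The induced metric of $f$ has at most $168(g-1)$ isometries by Hurwitz's theorem. Hence the number of possible data is bounded in terms of $g$, and there are at least $2^J/C$ congruence classes. Taking $N$ maximal with $CN^2\le A$ gives the lower bound.

Suppose that $f_S$ factors through a non-trivial covering. The fiber through $o$ consists of umbilics. So there is a local isometry $\iota$ from $o$ to another point in its $G$-orbit, with $f_S\circ\iota=f_S$. It preserves the metric $\abs q$ and the curvature lines. It therefore maps the corner of $P$ at $o$ to the corner of $\gamma P$ at $\gamma o$, for some $\gamma\ne1$ in $G$, and it agrees with $\gamma$ on the bisector $x=y$ of this corner. By analyticity, $\gamma$ fixes the image under $f_S$ of the whole bisector.

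The surfaces $f_S$ and $D_{S'}f_S$ have the same $q$. So by (a) this image contains a point within $C\varepsilon$ of $f_0(4a+4ai)$. The latter point has trivial stabilizer in $G$, because $f_0$ is an embedding and $4a+4ai$ is interior to $P$. For small $\varepsilon$ this is a contradiction.
\end{proof}

\section{Triply periodic surfaces}

The construction carries over to {\sc{cmc}} surfaces in $\bbR^3$, with the Schwarz P surface in place of the Lawson surface.

\begin{theorem}\label{thm:periodic}
For every sufficiently small $H>0$ there is $c>0$ such that for all large $A$ the flat torus $\bbR^3/\bbZ^3$ contains at least $e^{c\sqrt A}$ pairwise non-congruent closed immersed surfaces of genus $3$, constant mean curvature $H$ and area at most $A$.
\end{theorem}

\begin{proof}
The P surface is an embedded minimal surface of genus $3$ in $\bbR^3/\bbZ^3$. It is invariant under the cubic reflection group, which acts on the torus through a group $G$ of order $48$. The fundamental quadrilateral has one angle $\pi/3$ and three right angles, and the orbit of the first vertex consists of the eight umbilics. The only Jacobi fields are those of translations~\cite{Ross,EjiriShoda}, and none of these is invariant. By the implicit function theorem, for small $H$ there is a nearby equivariant surface $f_0$ of constant mean curvature $H$, again without invariant Jacobi fields. Rescale so that $H=1$, put $m=3$, and let $\calH$ denote the mean curvature minus $1$. The target $\bbS^3$ entered the preceding proofs in three places.

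First, identify $\bbR^3$ with $\mathrm{su}_2$ and put $\Phi=\frac i2(\deriv f)^{1,0}$. Flatness of~\eqref{eq:family} is then the equation $f_{xx}+f_{yy}=2f_x\times f_y$. The differential $q$ is a real multiple of the Hopf differential, so $\varsigma=\pm1$, and we take $\mu$ real. Since $\partial_\lambda\nabla^\lambda=\frac i2\deriv f$ at $\lambda=1$, the gauged family in Proposition~\ref{prop:dressing} belongs to
\[
    \tilde f=f+b'(1)\,\nu\,,\qquad b'(1)=\frac{1+\mu}{1-\mu}\,.
\]
Dressing with $-\nu$ again returns $f$. The formulas for $\tilde\omega$, $\tilde p$, $\tilde F$ and the area are unchanged.

Second, a reflection now has the form $f\circ w=efe+\mathrm{const}$ with a unit vector $e$. The connection $w^\ast\nabla^\lambda$ gauged by $e$ is $\nabla^{1/\lambda}$, and the reflected vector field corresponds to the line $(eL^\perp)\circ w$. Since $1/\mu=1/\ol\mu$, Proposition~\ref{prop:line} holds as before. In particular $\nu$ is single-valued on $U$, so the periods of $f$ are preserved.

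Third, in Proposition~\ref{prop:collar} the difference $f^{(J)}-f$ is the sum of the $J$ vectors $b'(1)\nu$. The $l$-th of them is
\[
    F_{l-1}\bigl(\diag(i,-i)+\Order(1/N)\bigr)F_{l-1}^{-1}\,,\qquad F_l=FK_1\cdots K_l\,.
\]
As $K_l$ is off-diagonal up to $\Order(1/N)$, consecutive terms cancel up to $\Order(1/N)$, and their derivatives cancel up to $\Order(\norm{\dot v}/N)$. This gives the same bounds on $f^{(J)}-f$.

The proof of Theorem~\ref{thm:construction}, with $\pi\abs G$ in (c), and the count in Theorem~\ref{thm:count} now apply without change.
\end{proof}

\end{document}
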